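\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Problem}[Th]{Problem}
\newtheorem{Quest}[Th]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Example}[Th]{Example}

\newcommand{\MC}{\mathbb{C}}
\newcommand{\MP}{\mathbb{P}}
\newcommand{\MQ}{\mathbb{Q}}
\newcommand{\MZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CP}{\mathcal{P}}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\PGL}{PGL}

\title[Embeddings of $\CA_5$ into the Cremona group]{Embeddings of the alternating group of rank $5$ into the Cremona group: classification outside a bounded family}
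\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
I classify the embeddings of $\CA_5$ into $\Cr_3(\MC)$ up to conjugacy, with the exception of a bounded family.
They form three series, and for each series I give a complete invariant.
The main tool applies to every finite group $G$: apart from a bounded number of moduli, a rationally connected $G$-threefold has a fibration respected by all equivariant birational maps.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Cr_n$ be the group of birational self-maps of $\MP^n$ over $\MC$.
The finite subgroups of $\Cr_2$ are described in \cite{DI09}.
In rank three, Prokhorov showed that exactly six finite simple non-abelian groups occur, and that the three largest have finitely many embeddings up to conjugacy \cite{Pr12}.
Krylov took the classification of the embeddings of these six groups as the motivating problem of \cite{Kr20}.
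I consider the group studied there, which is the only one of the six that acts on $\MP^1$.

\begin{Problem}
Describe all conjugacy classes of embeddings $\CA_5\hookrightarrow\Cr_3$.
\end{Problem}

Many particular Fano threefolds with an action of $\CA_5$ have been analyzed, see \cite{CS16,CPS16,PZ25}.
Krylov classified the del Pezzo fibrations on whose base $\CA_5$ acts trivially.
Among them he found quadric fibrations that give families of non-conjugate embeddings of arbitrarily large dimension \cite{Kr20}.
So no finite collection of families can contain all the embeddings.
I determine everything that lies beyond such a collection.

\begin{Th}\label{Main}
Outside a bounded family, every embedding $\CA_5\hookrightarrow\Cr_3$ belongs to exactly one of the three series of Examples \ref{ExI}, \ref{ExII}, and \ref{ExIII}, and the datum defining it is a complete invariant of its conjugacy class.
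Each series contains families of non-conjugate embeddings of arbitrarily large dimension.
\end{Th}

I do not enumerate the bounded family.
It contains all actions on Fano threefolds with canonical singularities, and their classification remains open.

\subsection{$G$-varieties and their fibrations}
Let $G$ be a finite group.
Conjugacy classes of embeddings $G\hookrightarrow\Cr_3$ are the same as rational threefolds with a faithful $G$-action, up to $G$-equivariant birational maps.

\begin{Def}
A set of $G$-varieties is \emph{bounded} if there is a projective family over a scheme of finite type, with a fiberwise $G$-action, such that every variety in the set is $G$-birational to a fiber.
If the varieties carry a divisor or a pencil, I also require its degree on that fiber to be bounded.
\end{Def}

\begin{Def}
A \emph{base} of a $G$-variety $X$ is a dominant equivariant rational map $X\dashrightarrow B$ whose general fiber is irreducible of positive dimension.
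I identify it with the subfield $\MC(B)\subset\MC(X)$, and say that $B$ \emph{dominates} $B'$ if $\MC(B')\subset\MC(B)$.
A base of a threefold is
\begin{itemize}
\item a \emph{congruence} if its generic fiber is birational to a conic;
\item a \emph{del Pezzo pencil} if its generic fiber is equivariantly birational to a del Pezzo surface with Du Val singularities.
\end{itemize}
The \emph{discriminant} $\Delta$ of a congruence $X\dashrightarrow S$ is a set of divisorial valuations of $\MC(S)$.
A valuation belongs to $\Delta$ if the conic has no smooth model over its valuation ring that is equivariant for its stabilizer.
On a given model $S$ the set $\Delta$ defines a reduced curve $\Delta_S$.
\end{Def}

In the following examples $G=\CA_5$.
An \emph{icosahedral line} $T$ is $\MP^1$ with one of the two faithful actions of $G$.
Given $T$, I write $L=\MC(T)$ and $k=L^G$.

\begin{Example}[Series I, \cite{Kr20}]\label{ExI}
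Let $V$ be one of the two irreducible $3$-dimensional representations of $G$, and let $q$ be the invariant quadratic form on it.
Let $a(u,v)$ be a binary form of positive even degree without multiple factors.
The equation
$$
a(u,v)\,w^2=q(x,y,z)
$$
defines a rational $G$-threefold fibered in quadrics over $\MP^1$.
Its \emph{datum} is $V$ together with the set of roots of $a$, up to $\PGL_2(\MC)$.
\end{Example}

\begin{Example}[Series II]\label{ExII}
Let $S$ be a rational surface with a faithful $G$-action, and let $\alpha\in\Br(\MC(S)^G)$ satisfy $2\alpha=0$.
Period equals index over the function field of a surface over an algebraically closed field of characteristic zero \cite{dJ04}, so $\alpha$ is the class of a conic.
The pull-back of this conic to $\MC(S)$ defines a $G$-threefold $X(S,\alpha)$.
It belongs to Series II if, up to a $G$-birational change of $S$, one of the following holds:
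\begin{enumerate}
\item[(a)] $\alpha$ vanishes in $\Br(\MC(S))$;
\item[(b)] $S=T\times\MP^1$ with the trivial action on the second factor, and the image of $\alpha$ in $\Br(\MC(S))$ is ramified in at most three geometric points of $\MP^1_L$.
\end{enumerate}
The \emph{datum} is the pair $(S,\alpha)$ up to $G$-birational maps of surfaces.

By \cite{DI09}, the surface $S$ is $G$-birational to $\MP^2$, to the quintic del Pezzo surface $S_5$, or to $T\times\MP^1$.
The classes in (a) are the $2$-torsion elements of $H^2(G,\MC(S)^*)$.
The map
$$
H^2(G,\MC(S)^*)\to H^2(G,\operatorname{Div}S)=\bigoplus_{\text{orbits of curves }D}\operatorname{Hom}(G_D,\MQ/\MZ)
$$
has finite kernel and cokernel, because the higher cohomology groups of $G$ with coefficients in $\MC^*$ and in $\Pic S$ are finite.
Thus $\alpha$ is determined, up to finitely many choices, by finitely many curves $D$ with sign characters of their stabilizers $G_D$.
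\end{Example}

\begin{Example}[Series III]\label{ExIII}
Let $T$ be an icosahedral line and let $Y$ be a surface over $k$.
Then $Y_L$ is the generic fiber of a $G$-threefold $X(T,Y)$ over $T$.
It belongs to Series III if $Y$ is a smooth del Pezzo surface with
$$
K_Y^2\leqslant 3\qquad\text{and}\qquad \rho(Y)=1<\rho(Y_L).
$$
The \emph{datum} is $T$ together with the isomorphism class of $Y$ over $k$.
\end{Example}

Theorem \ref{Main} is the union of the next two statements.

\begin{Th}\label{Th-Classification}
All threefolds of Series I, II, and III are rational.
There is a bounded set $\CB$ of $\CA_5$-threefolds with the following property.
A rational $\CA_5$-threefold $X\notin\CB$ is equivariantly birational to a member of exactly one of the series, and the datum of this member is determined by $X$.
\end{Th}

\begin{Th}\label{Th-Families}
For every $N$ there is an $N$-dimensional algebraic family of embeddings $\CA_5\hookrightarrow\Cr_3$ in which every conjugacy class occurs finitely many times.
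Such families exist in Series I, in Series II over each of $\MP^2$, $S_5$, and $T\times\MP^1$, and in Series III in each of the degrees $1$, $2$, and $3$.
\end{Th}

The uniqueness of the datum comes from a result about arbitrary finite groups.

\begin{Th}\label{Th-Canonical}
Let $G$ be a finite group.
There is a bounded family $\CP$ of normal projective $G$-surfaces with an invariant curve such that every rationally connected $G$-threefold $X$ satisfies at least one of the following:
\begin{enumerate}
\item $X$ is $G$-birational to a Fano threefold with canonical singularities;
\item $X$ has a congruence whose base has a model $S$ with $(S,\Delta_S)\in\CP$;
\item $X$ has exactly one del Pezzo pencil, and every congruence dominates it;
\item $X$ has no del Pezzo pencil and exactly one congruence.
\end{enumerate}
The threefolds in \emph{(1)} are bounded.
In \emph{(2)}, each member of $\CP$ gives finitely many threefolds, and the threefolds with $G$ acting faithfully on $S$ are bounded.
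\end{Th}

In the cases (3) and (4) every equivariant birational map respects the distinguished fibration.
Hence for each finite group, apart from a bounded number of moduli, conjugacy in $\Cr_3$ is a question about surfaces and conics over function fields.

Several ideas below are borrowed.
The chain of fibrations in Proposition \ref{Chain} comes from the proof of the Sarkisov program by Hacon and McKernan \cite{HM13}.
Sarkisov links were combined with boundedness of Fano varieties in \cite{BLZ21}.
Lemma \ref{NF} is an equivariant form of Sarkisov's theorem \cite{Sa82}.
That relative Brauer groups of function fields are large goes back to \cite{FKS81}.
The recent preprint \cite{CKPZ26} is used in Proposition \ref{Rational-conics}, and through it in Theorem \ref{Th-Classification}.

\subsection*{Notations and conventions}
The action of $G$ on a threefold is faithful, while the action on a base need not be.
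I consider $G$-threefolds up to $G$-birational maps.
The Picard rank of a surface $Y$ over its field of definition is $\rho(Y)$.
If a surface is fibered over a curve with general fiber $F$, then $\Delta\cdot F$ is computed on a model where the fibration is a morphism.

\section{The representatives of the classes of fibered rational $\CA_5$-threefolds}

In this section $G=\CA_5$.
Every orbit of $G$ on an icosahedral line has length at least $12$, and exactly $62$ points have a non-trivial stabilizer.
I also need the following facts.

\begin{Th}[{\cite{Is96}; for rational points see \cite{GHS03,KMM92}}]\label{Surfaces}
Let $Y$ be a smooth projective geometrically rational surface over $\MC(t)$.
Its rational points are dense, and the following hold.
\begin{enumerate}
\item If $K_Y^2\geqslant5$, then $Y$ is rational. A del Pezzo surface of degree $4$ is birational to a conic bundle.
\item If $Y$ is a del Pezzo surface with $\rho(Y)=1$ and $K_Y^2\leqslant3$, then every Mori fiber space birational to $Y$ is isomorphic to $Y$.
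\item If $Y$ is a relatively minimal conic bundle with $6$ or $7$ degenerate geometric fibers, then any two conic bundle structures on birational models of $Y$ differ by a birational self-map of $Y$.
\end{enumerate}
\end{Th}

In (3), the only links that change the conic bundle are induced by the Geiser and Bertini involutions.

\subsection{The general fiber is a conic}

\begin{Lemma}\label{Constant}
A conic over a field $K\supset\MC$ with a faithful $K$-linear action of $G$ is obtained from an icosahedral line by extension of scalars.
\end{Lemma}
\begin{proof}
The anticanonical embedding puts the conic into $\MP(V\otimes K)$, where $V$ is an irreducible $3$-dimensional representation.
This plane contains only one invariant conic.
\end{proof}

Let $X$ be rational and let $X\dashrightarrow S$ be a congruence.
If $G$ acts trivially on $S$, then $X$ is $G$-birational to $T\times\MP^2$ by the lemma.
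Otherwise the conic descends to $\MC(S)^G$, so $X=X(S,\alpha)$ for a unique $\alpha$.

\begin{Prop}\label{Rational-conics}
The threefold $X(S,\alpha)$ is rational if and only if it belongs to Series II.
\end{Prop}
\begin{proof}
Let $\beta$ be the image of $\alpha$ in $\Br(\MC(S))$.
In the case (a) the conic has a point.
In the case (b) the generic fiber over $T$ is birational to a conic bundle with at most three degenerate fibers, so it is rational by Theorem \ref{Surfaces} (1).

Conversely, suppose $X(S,\alpha)$ is rational.
On a smooth projective $G$-model $S$ let $R$ be the ramification curve of $\beta$, which is $G$-invariant.
Every component $E$ of $R$ satisfies
\begin{equation}\label{KR}
(K_S+R)\cdot E\geqslant0.
\end{equation}
Otherwise, by adjunction, $E$ is a smooth rational curve meeting $R-E$ in at most one point.
This is impossible, since the residue of $\beta$ is a non-trivial double cover of $E$ unramified outside $R-E$.

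Choose $S$ so that $R$ has simple normal crossings.
By \cite{Sa82}, the conic has a (non-equivariant) model which is a standard conic bundle over a blow up $S'$ of $S$.
Its degeneration curve is the ramification curve $R'$ of $\beta$ on $S'$.
The main theorem of \cite{CKPZ26} says that a standard conic bundle over a rational surface with $|2K_{S'}+R'|\neq\varnothing$ is not rational.
The pair $(S,\frac12R)$ is canonical, hence $|2K_S+R|=\varnothing$.

Run the $G$-equivariant minimal model program for $K_S+\frac12R$.
By \eqref{KR}, a curve which is negative for this divisor is $K_S$-negative, so the surfaces remain smooth.
The system $|2K_S+R|$ remains empty, because at each step $2K_S+R$ is the pull-back of its image plus an effective divisor.
Denote the result by $(S,R)$ again.
If $2K_S+R$ were nef, then
$$
\chi(2K_S+R)=1+\tfrac14(2K_S+R)^2+\tfrac14(2K_S+R)\cdot R\geqslant1.
$$
By Serre duality $-K_S-R$ would be effective, and then $K_S$ would be pseudo-effective.
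Thus the program ends with a Mori fiber space.

Suppose $S$ is a del Pezzo surface of invariant Picard rank one.
Then $S$ is $\MP^2$ or $S_5$, and $-(2K_S+R)$ is ample.
The only reduced invariant plane curve of degree at most $5$ is a smooth conic, which violates \eqref{KR}.
The system $|-K_{S_5}|$ has no invariant member, as $H^0(-K_{S_5})$ is the sum of the two irreducible $3$-dimensional representations (see \cite[Chapter~6]{CS16} for these facts).
So $R=0$ and $\beta\in\Br(S)=0$.

Suppose $S\to\MP^1$ is a conic bundle with fiber $F$ and $R\cdot F\leqslant3$.
If $G$ acts trivially on $\MP^1$, then $R\cdot F=0$, since the orbits on $F$ have length at least $12$.
Then $\beta=0$ by Tsen's theorem.
If the base is an icosahedral line $T$, then the generic fiber descends to a conic over $k$, which has a point.
Hence $S$ is $G$-birational to $T\times\MP^1$ over $T$, and (b) holds.
\end{proof}

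\subsection{The general fiber is a del Pezzo surface}

The case of the trivial action on the base is due to Krylov.

\begin{Prop}[{\cite[Section~2]{Kr20}}]\label{Krylov}
A $G$-equivariant Mori fibration in del Pezzo surfaces over $\MP^1$ with the trivial action on the base is $G$-birational over $\MP^1$ to $\MP^2\times\MP^1$, to $S_5\times\MP^1$, or to a member of Series I.
\end{Prop}

If the action on the base is faithful, then the generic fiber descends to $k$, and the threefold is $X(T,Y)$ for some $Y$.

\begin{Prop}\label{Rational-dP}
The threefolds of Series III are rational.
\end{Prop}
\begin{proof}
I show that $Y_L$ is rational over $L$.
The group $G$ acts on the non-zero lattice $\Lambda=K_Y^\perp\subset\Pic Y_L$ without non-zero invariants.
A non-trivial representation of $G$ over $\MQ$ has dimension at least $4$, so $\rho(Y_L)\geqslant5$.

Let $Y_L\to Y'$ be a contraction to a minimal surface.
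Then $\rho(Y')\leqslant2$, and each extremal contraction increases the degree.
If $Y'$ is not rational, then $K_{Y'}^2\leqslant4$.
This forces
$$
K_Y^2=1,\qquad \rho(Y_L)=5,\qquad K_{Y'}^2=4,\qquad\rho(Y')=2,
$$
and $Y_L\to Y'$ is the blow up of three $L$-points with exceptional curves $E_1,E_2,E_3$.
The del Pezzo surface $Y'$ is minimal, so it has two conic bundles, whose fibers satisfy $F_1+F_2\sim-K_{Y'}$.
The lattice $\Lambda$ has rank $4$ and contains the $24$ distinct roots
$$
\pm(E_i-E_j),\qquad \pm(F_l-E_i-E_j),\qquad\pm(K_Y+E_i).
$$
Hence its root system is $D_4$.
The automorphism group of $D_4$ has order $1152$, which is prime to $5$.
So $G$ acts trivially on $\Lambda$, a contradiction.
\end{proof}

\section{Rigidity results}

Here I prove Theorems \ref{Th-Canonical} and \ref{Th-Classification}.
I first connect any two Fano fibrations by a chain of nested ones.
Then I find which fibrations can lie below a congruence, and bound the exceptions.
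Until Subsection \ref{End}, $G$ is an arbitrary finite group, possibly trivial.

\subsection{Fano bases}
I treat two kinds of pairs $(X,\Delta)$ at once.
Either $X$ is a $G$-threefold and $\Delta=\varnothing$, or $X$ is a $G$-surface and $\Delta$ is an invariant set of divisorial valuations, finitely many of which are curves on any given model.
A \emph{good model} is a smooth projective $G$-model $W$ on which $\Delta_W$ has simple normal crossings.
If $W'\to W$ is a morphism of good models, then $K_{W'}+\frac14\Delta_{W'}$ is the pull-back of $K_W+\frac14\Delta_W$ plus an effective exceptional divisor.
So in the next definition $W$ may be replaced by any higher good model.

\begin{Def}\label{Fano-base}
Let $M$ be a $G$-invariant big and semiample $\MQ$-divisor on a good model $W$, and suppose that
$$
D=K_W+\tfrac14\Delta_W+M
$$
is pseudo-effective but not big.
I call the ample model $B$ of $D$ a \emph{Fano base} of $(X,\Delta)$.
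\end{Def}

I use the following results of \cite{BCHM10} and \cite[Theorem~3.3]{HM13}.
Let $A$ be an ample $\MQ$-divisor on $W$, and let $\Theta$ run over a rational polytope of klt boundaries.
For each pseudo-effective divisor $K_W+A+\Theta$, the minimal model program with scaling ends on a model where it is semiample.
These divisors form a rational polytope.
It is a finite union of relatively open rational polytopes, and the ample model is constant on each of them.
If one piece meets the closure of a second, then the ample model of the second dominates that of the first.
I also use that $\varepsilon$-log canonical Fano varieties of a given dimension are bounded \cite[Theorem~1.1]{Bi21}.

\begin{Lemma}\label{Bases}
The following hold.
\begin{enumerate}
\item The pairs $(X,\Delta)$ for which the point is a Fano base are bounded.
\item The Fano bases of positive dimension of a threefold are its congruences and its del Pezzo pencils.
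The point is a Fano base if and only if the threefold is $G$-birational to a Fano threefold with canonical singularities.
\item A one-dimensional base of a surface with rational general fiber $F$ and $\Delta\cdot F\leqslant7$ is a Fano base.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $W,M,D,B$ be as in Definition \ref{Fano-base}.
Represent $M$ by a small multiple of a general member of a free linear system.
Let $Y_0\to B$ be a minimal model of $D$.
The divisors contracted by $W\dashrightarrow Y_0$ are those in the stable base locus of $D$.
Hence $G$ acts on $Y_0$ by isomorphisms in codimension one.

On the generic fiber of $Y_0\to B$ the klt divisor $K+\frac14\Delta+M$ is $\MQ$-linearly trivial and $M$ is big.
So this fiber is of Fano type, and $G$ acts regularly on its anticanonical model $Y$.
The discrepancies of the pair do not decrease from $W$ to $Y_0$ and do not change from $Y_0$ to $Y$.
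The big divisor $M$ is not contracted.
Therefore the Fano variety $Y$ has discrepancies at least $-\frac14$, and it is canonical if $\Delta=\varnothing$.

If $B$ is a point, then $-rK_Y$ is very ample of bounded degree for an absolute constant $r$.
The group $G$ acts linearly on its sections, and $-K_Y-\frac14\Delta_Y$ is $\MQ$-linearly equivalent to an effective divisor.
This proves (1) and one direction of (2).

Conversely, suppose the generic fiber over $B$ is equivariantly birational to a Fano variety with canonical singularities.
Extend a very ample system $|-mK|$ on it to an invariant linear system on $X$, and resolve this system on a good model $\pi\colon W\to B$.
Let $mM'$ be its free part.
Then $K_W+M'$ has Iitaka dimension zero on the generic fiber.
In the situation (3), let instead $M'$ be an invariant ample $\MQ$-divisor with $(K_W+\frac14\Delta_W+M')\cdot F=0$.
In both cases $M=M'+\pi^*H$, with $H$ invariant and sufficiently ample, shows that $B$ is a Fano base.
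\end{proof}

\begin{Prop}\label{Chain}
The following hold.
\begin{enumerate}
\item Any two Fano bases of $(X,\Delta)$ are joined by a finite chain of Fano bases in which, of any two neighbors, one dominates the other.
\item Consider the triples $(X,\Delta,B)$, where $B$ is a one-dimensional Fano base which is not the only Fano base and is not dominated by another one. These triples are bounded.
\end{enumerate}
\end{Prop}
\begin{proof}
Let two Fano bases be given by $M_0$ and $M_1$ on the same good model $W$.
The divisor $K_W+\frac14\Delta_W$ is not pseudo-effective.
For $0\leqslant t\leqslant1$, let $M_t$ be the least multiple of $(1-t)M_0+tM_1$ such that $D_t=K_W+\frac14\Delta_W+M_t$ is pseudo-effective.
For $t=0,1$ this gives the original divisors.

The divisors $M_0$ and $M_1$ are big and semiample.
So each is $\MQ$-linearly equivalent to the sum of a common small ample divisor and an effective divisor with arbitrarily small multiplicities.
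Thus the results quoted above apply to the divisors $K_W+\frac14\Delta_W+aM_0+bM_1$, where $a,b\geqslant0$ and $a+b$ lies in a compact interval of positive numbers.
It follows that finitely many rational points $t_j$ divide $[0,1]$ into open intervals on which the ample model of $D_t$ is constant and dominates the ample models at the two ends.
No $D_t$ is big, so these models are Fano bases.
This proves (1).

In (2), join $B$ to another Fano base in this way.
The first base in the chain different from $B$ is the point.
So for some $t_j$ the ample model is the point, while on an adjacent interval it is $B$.
Construct $Y_0$ and $Y$ for $D_{t_j}$ as in the proof of Lemma \ref{Bases}.
The pair $(Y,\Delta_Y)$ is bounded, and it remains to bound the degree of the pencil on $Y$.

Take a rational $t$ in the interval close to $t_j$.
Every step of the program $W\dashrightarrow Y_0$ is then $D_t$-negative.
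Continuing it, I get a birational contraction $Y_0\dashrightarrow Y_t$ to a minimal model of $D_t$, with a morphism $Y_t\to B$.
Its general fiber $F$ is $\MP^1$ if $n=\dim X=2$.
If $n=3$, then $F$ is a surface with at most Du Val singularities, and $-K_F\equiv M_t|_F$ is big and movable, hence nef.
In both cases $(-K_F)^{n-1}\leqslant9$.
We have
$$
H^0(Y,-rK_Y)=H^0(Y_0,-rK_{Y_0})\subset H^0(Y_t,-rK_{Y_t}),
$$
and these sections restrict to sections of $-rK_F$.
So the image of $F$ on $Y$ has degree at most $9r^{n-1}$ with respect to $-rK_Y$.
\end{proof}

\subsection{Noether--Fano method for congruences}

\begin{Lemma}\label{NF}
Let $X\dashrightarrow S$ be a congruence with discriminant $\Delta$, and let $B\neq S$ be a Fano base of $X$ dominated by $S$.
If $B$ is a point, then $K_S+\frac14\Delta_S$ is not pseudo-effective on good models of $(S,\Delta)$.
If $B$ is a curve, then the general fiber $F$ of $S\dashrightarrow B$ is rational and $\Delta\cdot F\leqslant7$.
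\end{Lemma}
\begin{proof}
Let $B$ be given by $D=K_W+M$, with a minimal model $Y_0\to B$.
By equivariant flattening and resolution, I may replace $W$ and $S$ by higher good models such that $\pi\colon W\to S$ and $S\to B$ are morphisms, and every divisor mapped to a point by $\pi$ is exceptional over $Y_0$.
Let $f$ be a general fiber of $\pi$.
As $D\cdot f\geqslant0$, the number $\lambda=2/(M\cdot f)$ is at most $1$.

Over the local ring of a curve on $S$, the threefold $W$ is a regular fibered surface.
Run the equivariant minimal model program for these surfaces, first for $K+\lambda M$ and then for $K$.
Since $M$ is nef, only orbits of $(-1)$-curves are contracted.
The first program ends when $K+\lambda M$ is trivial on all vertical curves, so the second is crepant for it.
Over the complement $U$ of a finite subset of $S$, the result is an equivariant conic bundle $p\colon Z\to U$ with $Z$ smooth.
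The closure $\Delta'$ of its degeneration curve contains $\Delta_S$.
There is a $\MQ$-divisor $A$ on $S$ with
$$
K_Z+\lambda M_Z\sim_\MQ p^*A,\qquad K_W+\lambda M\sim_\MQ\pi^*A+E+E',
$$
where $E$ is effective and $E'$ is supported over $S\setminus U$.
The standard formula $p_*(K_Z^2)\sim_\MQ-4K_S-\Delta'$ for conic bundles gives
$$
4A\sim_\MQ 4K_S+\Delta'+\lambda^2p_*(M_Z^2).
$$
Each contraction adds an effective cycle to the square of $M$, so $p_*(M_Z^2)-\pi_*(M^2)$ is effective.
The class $\pi_*(M^2)$ is big.
To see this, write the big divisor $M$ as the pull-back of a small ample divisor plus an effective divisor, and intersect with a general representative of $M$.
Therefore $A-K_S-\frac14\Delta_S$ is big.

Let $C$ be a general complete intersection curve in a general fiber of $Y_0\to B$.
It lifts to $W$ and misses the divisors exceptional over $Y_0$, in particular $E'$.
Such curves cover $W$.
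They pass through two general points of a fiber of dimension at least two, so they are not contracted by $\pi$.
Hence
$$
0=D\cdot C\geqslant(K_W+\lambda M)\cdot C\geqslant A\cdot\pi_*C>\big(K_S+\tfrac14\Delta_S\big)\cdot\pi_*C .
$$
The curves $\pi(C)$ cover $S$, and $\pi(C)=F$ if $B$ is a curve.
Both assertions follow.
\end{proof}

\subsection{Boundedness}

\begin{Lemma}\label{Bounded-conics}
Let $S$ be a normal projective $G$-surface with an invariant curve $\Theta$.
There are finitely many $G$-threefolds with a congruence over $S$ such that $\Delta_S\subset\Theta$.
If $(S,\Theta)$ runs over a bounded family and $G$ acts faithfully on $S$, then these threefolds are bounded.
\end{Lemma}
\begin{proof}
Let $N$ be the kernel of the action on $S$.
Remove from $S$ its singular points, the curve $\Theta$, and the points where $G/N$ does not act freely.
Let $U$ be the quotient of the remaining surface by $G/N$.
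The group $\Br(U)[2]$ is a quotient of the finite group $H^2(U,\mu_2)$, and $U$ has finitely many \'etale covers of any given degree.

Suppose $N$ is trivial.
The conic descends to $\MC(U)$, and so do its smooth equivariant models.
By purity its class lies in $\Br(U)[2]$.
This class determines the threefold.

Suppose $N$ is not trivial.
There are finitely many faithful actions of $N$ on $\MP^1$, so I fix one of the conics $C$ and consider the conics $C'$ which are geometrically $N$-isomorphic to it.
The group $H=\Aut_N(C)$ and its torsor $\Isom_N(C,C')$ carry semilinear actions of $G/N$, so they descend to $\MC(U)$.
The descended torsor determines $C'$ with its $G$-action.
The smooth models show that the group and the torsor have good reduction along every curve of $U$.
In particular, there are finitely many possibilities for the induced torsor under $H/H^0$.
If $N$ is not cyclic, then $H$ is finite and I am done.
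If $N$ is cyclic, then $H^0$ is a one-dimensional torus.
After replacing $C$ by one of finitely many of the conics $C'$, the torsor reduces to an $H^0$-torsor with good reduction.
The group $H^1(\MC(U),H^0)$ is zero or the relative Brauer group of a quadratic extension.
Hence this torsor is determined by a class in $\Br(U)[2]$.

Now let $N$ be trivial and let the surfaces $U$ be the fibers of a family $\mathcal U\to Z$.
By Noetherian induction I may assume that $Z$ is irreducible, and replace it by a dense open subset of a finite cover whenever needed.
By constructibility and generic base change \cite[Th.~finitude, 1.9]{De77}, I may then assume that finitely many classes $\xi_j\in H^2(\mathcal U,\mu_2)$ restrict to all the elements of $H^2(U_z,\mu_2)$ for every $z$.
By \cite{dJ04}, the Brauer class of $\xi_j$ is a symbol $(a_j,b_j)$ over the function field of the geometric generic fiber.
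After replacing $Z$ again, this equality holds on an open subset of $\mathcal U$ meeting every fiber.
Thus all the conics in question occur in the finitely many families $x^2=a_jy^2+b_jz^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th-Canonical}]
Let $\CP$ be the bounded family given by Lemma \ref{Bases} (1) for surfaces.
Suppose that neither (1) nor (2) holds.
The threefold $X$ has a Fano base by the equivariant minimal model program.
Every Fano base is a congruence or a del Pezzo pencil.

Let $S$ be a congruence.
By Lemmas \ref{NF} and \ref{Bases} (3), every del Pezzo pencil dominated by $S$ is a Fano base of the pair $(S,\Delta)$.
The point is not a Fano base of this pair, so by Proposition \ref{Chain} (1) the pair has at most one Fano base.
Thus every congruence dominates at most one del Pezzo pencil.

Consider the graph of Fano bases of $X$, in which a congruence is joined to the pencils it dominates.
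It is connected by Proposition \ref{Chain} (1), and every congruence has valence at most one.
So it is either a star centered at a pencil or a single congruence.
These are the cases (3) and (4).
The last assertions follow from Lemmas \ref{Bases} and \ref{Bounded-conics}.
\end{proof}

I need a counterpart of Lemma \ref{Bounded-conics} for pencils.

\begin{Lemma}\label{Bounded-dP}
Fix a bounded set of threefolds with a rational map to $\MP^1$, without group action.
Consider the smooth del Pezzo surfaces over $\MC(t)$ of Picard rank one and degree at most $3$ which are birational to the generic fiber of one of these maps.
They lie in finitely many algebraic families.
The actions of $G$ on them that cover an action on $\MP^1$ give a bounded set of $G$-threefolds.
\end{Lemma}
\begin{proof}
Let $Z$ be the parameter space, in which I include the choice of the coordinate $t$ and of the action of $G$ on $\MP^1$.
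As before, I assume that $Z$ is irreducible and freely replace it by open subsets of finite covers.
Let $\Omega$ be the algebraic closure of $\MC(Z)$.
I may assume that the generic surface, which is defined over $\Omega(t)$, is geometrically rational.
Resolve it, run the minimal model program, and spread out.
This gives a birational model $Y_z$ of the generic fiber for every $z\in Z$.
If these models are conic bundles or have degree at least $4$, then no $z$ is relevant, by Theorem \ref{Surfaces}.
So the $Y_z$ are del Pezzo surfaces of degree at most $3$.

Given a finite \'etale cover of a dense open subset of $Z\times\MP^1$, I may assume that the irreducible components of its fiber over $\Omega$ specialize bijectively to those of its fiber over every $z$.
Applied to the scheme of $(-1)$-curves, this gives $\rho(Y_z)=1$.
By Theorem \ref{Surfaces} (2), the surfaces of the lemma are then among the $Y_z$.

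These surfaces have finite automorphism groups, so the same remark applies to the schemes $\Isom(Y_z,g^*Y_z)$ for $g\in G$.
Their $\MC(t)$-points are the components of degree one over $\MP^1$.
Hence they are specializations of the finitely many $\Omega(t)$-points, and the actions of $G$ lie in finitely many families as well.
\end{proof}

\subsection{The icosahedral group}\label{End}
Let $G=\CA_5$.
Two kinds of fibrations over an icosahedral line remain to be bounded.

\begin{Lemma}\label{Exceptions}
The rational $G$-threefolds $X(T,Y)$ such that one of the following holds are bounded:
\begin{enumerate}
\item $Y$ is a smooth del Pezzo surface with $K_Y^2\leqslant3$ and $\rho(Y_L)=1$;
\item $Y$ is a relatively minimal conic bundle with $4$ or $5$ degenerate geometric fibers.
\end{enumerate}
\end{Lemma}
\begin{proof}
In the case (1), forget the action of $G$.
Then $T$ is a Fano base, and no congruence dominates it by Theorem \ref{Surfaces} (2).
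The point is a Fano base too, since the threefold is rational.
So the pencil is bounded by Proposition \ref{Chain} (2), and Lemma \ref{Bounded-dP} applies.

In the case (2), the threefold is $X(S,\alpha)$ with $S=T\times\MP^1$.
Let $\Delta$ be the discriminant and let $R$ be the set of valuations where the image $\beta\in\Br(\MC(S))$ of $\alpha$ is ramified.
I compare these two sets.

The valuations in $\Delta$ that dominate $T$ lie over the closed points $P\in\MP^1_k$ where $\alpha$ is ramified.
Such a point has degree at most $5$.
Hence the Galois group of $L\cdot k(P)$ over $k(P)$ has index at most $5$ in $G$.
It is $\CA_4$ or $\CA_5$, so it has no subgroup of index two.
Therefore the residue of $\alpha$ at $P$ remains non-trivial over $L\cdot k(P)$, and these valuations belong to $R$.
A valuation with trivial stabilizer belongs to $\Delta$ if and only if it belongs to $R$.
So $\Delta\setminus R$ lies over the $62$ points of $T$ with a non-trivial stabilizer.

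In particular $R\cdot F\in\{4,5\}$ for the fiber $F$ over $T$, so $T$ is a Fano base of $(S,R)$ and $\beta\neq0$.
By Proposition \ref{Rational-conics}, the surface $S$ has an invariant pencil of rational curves $F'$ with $R\cdot F'\leqslant3$.
It is a different Fano base of $(S,R)$.
By Proposition \ref{Chain} (2), there is a model of $S$ in a bounded family on which $R$ and the pencil $T$ have bounded degree.
On this model $\Delta$ has bounded degree, and Lemma \ref{Bounded-conics} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th-Classification}]
Series II and III are rational by Propositions \ref{Rational-conics} and \ref{Rational-dP}.
Series I is rational since its generic fiber is a quadric with a point.

Let $\CB$ consist of the rational threefolds in the cases (1) and (2) of Theorem \ref{Th-Canonical} and the threefolds of Lemma \ref{Exceptions}.
A congruence with the trivial action on the base occurs only for $T\times\MP^2$, which is Fano.
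So $\CB$ is bounded.
Let $X\notin\CB$ be rational.
By Proposition \ref{Rational-conics}, its presentations as a member of Series II are exactly its congruences.

Suppose $X$ is in the case (4) of Theorem \ref{Th-Canonical}.
Then $X$ belongs to Series II with a unique datum.
It does not belong to Series I or III, whose members have a del Pezzo pencil.
From now on $X$ has a unique del Pezzo pencil $X\dashrightarrow B\cong\MP^1$, and every congruence dominates $B$.

Suppose $G$ acts trivially on $B$, so $X$ is not in Series III.
I claim that $X$ has no congruence.
If $S$ were one, the general fiber $F$ of $S\dashrightarrow B$ would be an icosahedral line with $\Delta\cdot F\leqslant7$ by Lemma \ref{NF}, hence with $\Delta\cdot F=0$.
Gluing smooth local models, I get an equivariant model of the generic fiber of $X$ over $B$ which is a form of a ruled surface $\mathbb F_e$.
If $e>0$, then the negative section is invariant, so $\alpha=0$ and $X$ is $G$-birational to $S\times\MP^1$.
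If $e=0$, then this model is a product of two conics.
In both cases Lemma \ref{Constant} and Tsen's theorem show that $X$ is $G$-birational to $\MP^1\times\MP^1\times\MP^1$, which lies in $\CB$.
This proves the claim.

Thus $X$ is not in Series II, and the equivariant minimal model program over $B$ ends with a del Pezzo fibration.
By Proposition \ref{Krylov}, the threefold $X$ belongs to Series I.
The generic fiber is a quadric of invariant Picard rank one, and all its geometric $G$-orbits have length at least $12$.
A Sarkisov link from it would blow up an invariant set of fewer than $K^2=8$ points, so there are no links.
As $B$ is unique, any two presentations of $X$ in Series I have $G$-isomorphic generic fibers, up to an automorphism of $B$.
The $G$-quadric determines $V$, and its discriminant determines the roots of $a$.

Suppose now that $B=T$ is an icosahedral line, so $X$ is not in Series I.
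Then $X=X(T,Y)$, and $X$ determines $T$ and the birational class of $Y$ over $k$.
The congruences of $X$ are the conic bundle structures on birational models of $Y$.

Assume that there is one.
Then $X$ is in Series II, and it is not in Series III by Theorem \ref{Surfaces} (2).
The relatively minimal model of the conic bundle has $\Delta\cdot F\leqslant7$ degenerate geometric fibers by Lemma \ref{NF}.
If there are at most $3$, then $Y$ is rational over $k$ and $X=T\times\MP^2\in\CB$.
If there are $4$ or $5$, then $X\in\CB$ by the definition of $\CB$.
So there are $6$ or $7$.
By Theorem \ref{Surfaces} (3), any two congruences differ by a $G$-birational self-map of $X$, hence they have the same datum.

Finally, assume that there is none, so $X$ is not in Series II.
By Theorem \ref{Surfaces}, I can take $Y$ to be a del Pezzo surface with $\rho(Y)=1$ and $K_Y^2\leqslant3$, and this model is unique up to isomorphism.
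Since $X\notin\CB$, we have $\rho(Y_L)>1$.
So $X$ belongs to Series III with a unique datum.
\end{proof}

\section{Families in the three series}

In this section $G=\CA_5$ and I prove Theorem \ref{Th-Families}.
It is enough to construct families of rational $G$-threefolds.
Indeed, the geometric generic fiber of such a family is rational, so over an open subset of a finite cover of the base it gives a family of embeddings into $\Cr_3$.
For Series I the statement is the main result of \cite{Kr20}.

\subsection{Series II}
Let $S$ be $\MP^2$, $S_5$, or $T\times\MP^1$.
Choose an involution $\tau\in G$ and write $\MC(S)=\MC(S)^\tau(\sqrt b)$.
Let $\mathcal L$ be the pull-back of a sufficiently ample complete linear system on $S/\tau$.
A general $D\in\mathcal L$ is smooth and irreducible, its stabilizer is $\langle\tau\rangle$, and $\tau$ acts on it non-trivially.
Fix $D_0\in\mathcal L$, choose $f_D\in\MC(S)^\tau$ with divisor $D-D_0$, and set
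$$
\alpha_D=\operatorname{cores}_{\MC(S)^\tau/\MC(S)^G}(b,f_D).
$$
This class is $2$-torsion.
It vanishes over $\MC(S)$, because corestriction maps $H^2(\langle\tau\rangle,\MC(S)^*)$ to $H^2(G,\MC(S)^*)$.
So $X_D=X(S,\alpha_D)$ belongs to Series II.
As in Lemma \ref{Bounded-conics}, these threefolds form a family over an open subset of a finite cover of the parameter space.

Let $\overline D$ be the image of $D$ on $S/G$.
Among the curves on $S/\tau$ lying over $\overline D$, the symbol $(b,f_D)$ is ramified only along $D/\tau$.
Its residue there is the non-trivial double cover $D\to D/\tau$, and $D/\tau\to\overline D$ is birational.
Hence $\alpha_D$ is ramified along $\overline D$, and $D$ belongs to the discriminant $\Delta$ of $X_D$.

The pair $(S,\frac14D)$ is canonical and $K_S+\frac14D$ is ample.
So $K+\frac14\Delta$ is big on good models.
By Lemma \ref{NF} and Proposition \ref{Chain} (1), the surface $S$ is the only Fano base of $X_D$.
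Thus $X_D$ determines the finitely many non-rational curves in $\Delta$, and $D$ is one of them.

The members of $\mathcal L$ isomorphic to a given smooth curve form a family of dimension at most $h^0(D,T_S|_D)=h^0(S,T_S)\leqslant8$.
So there is a subfamily of dimension at least $\dim\mathcal L-8$ in which every birational class occurs finitely many times.
This dimension is arbitrarily large.

\subsection{Series III}
Let $\CM_d$ be the space of $9-d$ ordered points of $\MP^2$ in general position, modulo $\PGL_3$.
It is a rational variety and a fine moduli space of marked del Pezzo surfaces of degree $d$.
The Weyl group $\mathrm W(E_{9-d})$ acts on it by changing the marking.
Using a root subsystem of full rank, I choose a subgroup $\Gamma=G\times\Gamma'$ of the Weyl group as follows.
\begin{center}
\begin{tabular}{c|c|l|l}
$d$ & subsystem & $G$ & $\Gamma'$\\ \hline
$1$ & $A_4+A_4\subset E_8$ & diagonal in $\mathrm W(A_4)\times\mathrm W(A_4)$ & trivial\\
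$2$ & $A_5+A_2\subset E_7$ & transitive in $\mathrm W(A_5)=\mathcal S_6$ & $\MZ/3\subset\mathrm W(A_2)$\\
$3$ & $A_5+A_1\subset E_6$ & transitive in $\mathrm W(A_5)=\mathcal S_6$ & $\MZ/2=\mathrm W(A_1)$
\end{tabular}
\end{center}
In each case $\Gamma$ fixes no non-zero vector of the root lattice, while $\Gamma'$ does.

Compose $L$ with a cyclic extension of $k$ with group $\Gamma'$.
Twist $\CM_d$ by the resulting $\Gamma$-extension of $k$.
A $k$-point of the twist gives, by descent, a del Pezzo surface $Y$ over $k$ on whose geometric Picard group the Galois group acts through $\Gamma$.
Thus $\rho(Y)=1<\rho(Y_L)$.

The twist is geometrically rational.
By \cite{GHS03,KMM92}, a smooth projective model of it over $T/G$ has sections through any number of general points.
So its $k$-points form families of arbitrarily large dimension.
Only finitely many of them give the same moduli map $T/G\dashrightarrow\CM_d/\mathrm W(E_{9-d})$.

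No congruence of $X(T,Y)$ dominates $T$, by Theorem \ref{Surfaces} (2).
Suppose $T$ is not the only Fano base.
Then the equivariant pencil $X(T,Y)\dashrightarrow T$ is bounded by Proposition \ref{Chain} (2).
So is its quotient by $G$, whose generic fiber is birational to $Y$.
By Lemma \ref{Bounded-dP}, the moduli maps of such $Y$ form a constructible set of bounded dimension.
For a general member of a family of larger dimension, $T$ is therefore the only Fano base, and $X(T,Y)$ determines $Y$ by Theorem \ref{Surfaces} (2).
This completes the proof of Theorem \ref{Th-Families}.

\medskip

The bound for $\CB$ comes from general boundedness theorems, and the proof does not list its members.
The main step towards a list would be the following.

\begin{Quest}
Which rational Fano threefolds with an action of $\CA_5$ have neither a congruence nor a del Pezzo pencil?
Do they form finitely many equivariant birational classes?
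\end{Quest}

\end{document}
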